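# Roughness and energy distribution of a vortex line in the three-dimensional XY model with random phase shifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the ground state scaling of a single vortex line pinned at two points a distance $L$ apart. The full Biot–Savart interaction is kept and overhangs are allowed. For sufficiently large core energy we prove that the line wanders a distance $L^{3/4}(\ln L)^{-1/2}$, up to powers of $\ln\ln L$. This establishes $\zeta=3/4$ and disproves the Flory form $L^{3/4}(\ln L)^{-1/4}$. The ground state energy is asymptotically Gaussian. Its variance grows as $L\ln L$, so that $\omega=1/2$, with an amplitude exactly one quarter of that of a straight line. The logarithmic part of the line tension is not renormalized.

## I. Introduction

Vortex lines decide whether an XY ferromagnet can remain ordered in the presence of quenched frustration. A standard example is
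$$
\mathcal H=-J\sum_{\langle ij\rangle}\cos(\theta_i-\theta_j-A_{ij}) \tag{1}
$$
on the cubic lattice, with independent centered Gaussian phase shifts of variance $\sigma$.

Li, Nattermann, Rieger and Schwartz [1] derived the continuum vortex Hamiltonian of (1) and argued that order survives if one stretched line has a roughness exponent $\zeta<1$. Their Flory argument gave a transverse displacement $u\sim[\sigma L^3/\ln L]^{1/4}$. They also excluded overhangs, expanded in gradients and replaced the logarithmic stiffness by a constant. A self-consistent expansion for the resulting directed polymer gave $\zeta=3/4$ and $\omega=1/2$, while simulations gave $0.78\pm0.04$ and $0.56\pm0.02$.

Long range order in (1) has since been proved on the Nishimori line [2], by a method that does not address the shape of vortices. Lines in isotropically correlated potentials have been studied numerically [3] and by functional renormalization [4]. Rigorous results include superdiffusivity for noise that is white along the line [5], scaling relations for harmonic elasticity [6], exact exponents in Brownian and fractional Brownian potentials [7], and exponents in the limit of many transverse dimensions [8]. These rigorous results concern directed objects with local elasticity and disorder that is independent along the object. A vortex has none of these properties.

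Here we treat the single line Hamiltonian at $T=0$ without the three approximations just listed, assuming a large core energy. We prove the exponents, find the power of the logarithm, which differs from that of Ref. [1], and obtain the limiting distribution of the energy.

Several ideas are borrowed. The lower bound on the self-energy uses the growing discs of Sandier and Jerrard [9]. From first passage percolation we take the use of curvature and isotropy [10], the comparison of parallel lines [11], and the combination of end point averaging with hypercontractivity [12,13]. The main new step, which makes these tools applicable, is an approximate additivity law for the nonlocal energy.

## II. Single vortex line Hamiltonian

We measure lengths in units of the core radius and energies in units of $\pi J/2$. The core is described by a smooth radial probability density $\rho$ supported in the unit ball. The regularized Coulomb kernel $G=\rho*\rho*|x|^{-1}$ equals $1/|x|$ for $|x|\ge2$. A line of unit charge along any rectifiable curve $\gamma$, of length $|\gamma|$, has the energy
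$$
H(\gamma)=\kappa|\gamma|+M(\gamma)+gX(\gamma),\qquad g^2=4\sigma/\pi, \tag{2}
$$
where $\kappa$ is the core energy, $M(\gamma)=M(\gamma,\gamma)$, and
$$
M(\alpha,\beta)=\int_\alpha\int_\beta G(x-x')\,dx\cdot dx',\qquad X(\gamma)=\int_\gamma V\cdot dx . \tag{3}
$$
The centered Gaussian field $V$ has $\langle V_i(x)V_j(x')\rangle=\delta_{ij}G(x-x')$. Thus $M$ is also the covariance of $X$.

Apart from the core term, (2) is the vortex Hamiltonian of Ref. [1]. As there, we have dropped a total derivative from the disorder term. It depends only on the end points and has variance $O(L)$, so it does not affect our results.

Let $E_L$ be the minimum of $H$ over all curves from $0$ to $Le_z$. Let $u$ be the largest distance of a minimizing curve from the segment joining its ends. Put
$$
\lambda=\ln L,\qquad \mu=\ln\ln L .
$$
We will prove the following.

*For every $\sigma>0$ there is a $\kappa_0(\sigma,\rho)$ such that, for $\kappa\ge\kappa_0$ and $L\to\infty$, all ground states satisfy*
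$$
\mu^{-2}\le \frac{u}{L^{3/4}(\ln L)^{-1/2}}\le\mu \tag{4}
$$
*with probability tending to one. The standardized energy converges in law to a Gaussian, and*
$$
\operatorname{Var}E_L=\tfrac12g^2L\ln L\,\bigl[1+O(\sqrt{\mu/\lambda})\bigr], \tag{5}
$$
$$
\langle E_L\rangle=2L\ln L+\tau L+O(L^{1/2}\mu^{3/2}) \tag{6}
$$
*for some constant $\tau$.*

Below, $L$ is large and $C,c$ are positive constants independent of $L$ and of the curves. Until the end of Sec. IV they are also independent of $\kappa$ and of the small parameter $\varepsilon$ introduced in Sec. III.

The chord of an arc $\alpha$ is denoted by $\bar\alpha$ and its length by $\ell(\alpha)$. The self-energy $m(\ell)$ of a straight segment obeys
$$
m'(\ell)=2\int_0^\ell G(t)\,dt=2\ln(1+\ell)+O(1), \tag{7}
$$
and $m(\ell)=2\ell\ln\ell+\text{const}\cdot\ell+\text{const}$ for $\ell\ge2$. We define the reduced energy $K(\alpha)=H(\alpha)-m(\ell(\alpha))$ and call $F(a,b)$ its minimum over curves from $a$ to $b$. By isotropy, $\langle F(a,b)\rangle=f(|a-b|)$ for some function $f$.

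It is useful to separate length scales. Choose a smooth radial $\phi\ge0$, supported in the unit ball, such that $\phi_t=\phi(\cdot/t)$ satisfies $\int_0^\infty t^{-5}\phi_t*\phi_t\,dt=1/|x|$. With
$$
Y_\gamma(x,t)=t^{-5/2}\int_\gamma(\phi_t*\rho)(x-y)\,dy \tag{8}
$$
we have $M=\|Y_\gamma\|^2$ and $X=(W,Y_\gamma)$, where $W$ is a vector white noise in $(x,t)$.

We divide $t$ into shells labelled $s=1,2,4,\dots$, namely $(0,1]$ for $s=1$ and $(s/2,s]$ otherwise. Then $M=\sum_sM_s$ and $X=\sum_sX_s$. The kernel of $M_s$ satisfies
$$
0\le G_s(x)\le \frac Cs\,\mathbf 1_{|x|\le4s},\qquad 0\le\hat G_s(k)\le C|\hat\rho(k)|^2\min(s^2,k^{-2}). \tag{9}
$$
A *cell* $Q$ is the product of the shell $s$ with a cube from a grid of spacing $s$. The noise in $Q$ generates a field $V_Q$ supported in the concentric cube $Q'$ of side $5s$.

## III. Stability of the line

We begin with a deterministic bound. *For every curve,*
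$$
U(\alpha):=M(\alpha)-2\ell\ln\ell+C_0|\alpha|\ge0,\qquad \ell=\ell(\alpha), \tag{10}
$$
*with $C_0$ independent of the shape of $\rho$.*

Only large $\ell$ needs proof. Put the ends on the $z$-axis at heights $0$ and $\ell$. Let $j$ be the unit current along $\alpha$ and $v=\nabla\times(\rho*|x|^{-1}*j)$. Fourier transformation gives $4\pi M\ge\int|v|^2$. In a plane at height $z$ with $d=\min(z,\ell-z)>1$ we have $\nabla\times v=4\pi\rho*j+O(d^{-2})$, where the last term comes from the ends.

Cover the unit neighborhood of $\alpha$ by at most $C|\alpha|$ balls of radius 3. Its section at height $z$ is then covered by discs of total radius $r(z)\ge1$, with $\int_0^\ell r\,dz\le C|\alpha|$. Dilate each disc about its center by $e^t$. Whenever two discs meet, including at $t=0$, replace them by one containing both, with the sum of their radii. The total radius is $re^t$, and the swept annuli are disjoint.

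The flux of $\rho*j$ through each disc is an integer intersection number, and these integers sum to one. At each $t$, some boundary circle therefore carries a circulation of modulus at least $4\pi-Cr^2e^{2t}/d^2$. The Cauchy–Schwarz inequality on this circle gives, for $r<d$,
$$
\int_{\text{plane}}|v|^2\ge\int_0^{\ln(d/r)}\bigl(8\pi-Cr^2e^{2t}/d^2\bigr)\,dt\ge8\pi\ln(d/r)-C .
$$
The final bound is trivial if $r\ge d$. Integrating over $z$ and using $\ln r\le r$ proves (10).

Now smear the core once more with $s^{-3}\rho(\cdot/s)$. By rescaling (10), the new self-energy is at least $2\ell\ln(\ell/2s)-C_0|\alpha|$. Since $1-|\hat\rho(sk)|^2\ge c\min(1,s^2k^2)$, Eq. (9) shows that the smearing lowers $M$ by at least $cM_s$. Hence
$$
M_s(\alpha)\le C\,[U(\alpha)+\ell\ln 2s]. \tag{11}
$$

Next we bound the disorder. Let $R=\lambda^2$. *With probability at least $1-L^{-10}$, every curve meeting the ball $|x|\le L^2$ satisfies*
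$$
|X(\alpha)|\le C\bigl(n+\sqrt{nU(\alpha)}\bigr),\qquad n=|\alpha|+R . \tag{12}
$$

The $k$-th derivatives of $V_Q$ have variance $O(s^{-1-2k})$. By Sobolev's inequality, $\sup|V_Q|\le Cs^{-1/2}$ with probability at least $1/2$. Borell's inequality [14] states that if a set has Gaussian measure at least $1/2$, its $t$-neighborhood in the Cameron–Martin norm has measure at least $1-e^{-t^2/2}$. Thus $V_Q$ is the sum of a field bounded by $Cs^{-1/2}$ and a field generated by a function in $L^2(Q)$ of norm $d_Q$. The $d_Q$ are independent, and $\langle e^{d_Q^2/4}\rangle\le C$.

The cells of shell $s$ for which $Q'$ meets $\alpha$ form a connected set of $N\le C(1+|\alpha|/s)$ cubes. There are at most $L^6C^N$ such sets of size $N$. An exponential Chebyshev bound and a sum over sets, $N$ and $s$ give $\sum d_Q^2\le C[N+\ln(Ls)]$ for all of them, with the stated probability. Consequently
$$
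|X_s(\alpha)|\le C|\alpha|s^{-1/2}+C\sqrt{M_s(\alpha)\,[\,|\alpha|/s+\ln(Ls)\,]} . \tag{13}
$$
We insert (11) for $s\le n$ and $M_s\le Cn^2/s$ for $s>n$. Since $(\ln n)^3\ln(Ln)\le Cn$ for $n\ge R$, summing over shells gives (12).

In particular $g|X|\le U/2+Cn$. As $U\le C(\ell+1)$ for a segment, we obtain
$$
K(\alpha)\ge(\kappa-C)|\alpha|-CR,\qquad K(\bar\alpha)\le(\kappa+C)\ell+CR . \tag{14}
$$
For large $\kappa$, no closed loop that meets the ball and is longer than $C\ln^2L$ has negative energy. Ground states exist by compactness and have $|\gamma|\le2\ell+R$.

Applying (14) with all larger values of $L$ also gives $\langle F^4\rangle=O(L^4)$ for chords of length $O(L)$. The same holds for the minimum over any class of curves containing the chord. Events of probability $O(L^{-10})$ may therefore be ignored in means and variances.

We now show that the line cannot crumple locally. *Given a small $\varepsilon>0$, take $\kappa\ge C/\varepsilon$. When (12) holds, each arc $\alpha$ of a ground state $\gamma$ with ends in $|x|\le40L$ satisfies*
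$$
|\alpha|-\ell(\alpha)\le3\varepsilon(|\alpha|+R), \tag{15}
$$
$$
M(\alpha)\le C_1(|\alpha|+R^2)\lambda . \tag{16}
$$

The excess $|\alpha|-\ell(\alpha)$ increases when the arc is enlarged. For (15) it suffices to show, for $w=3^jR$ with $j\ge0$, that arcs of length at most $w$ have excess at most $\varepsilon w$. This is trivial for very large $j$, and we proceed by downward induction.

Extend such an arc $\alpha$ by a length $w$ on each side, stopping if an end of $\gamma$ is reached. Let $e$ be the chord direction of the extended arc $\alpha^+$. In the arclength parametrization, $\int_{\alpha^+}(1-\dot\gamma\cdot e)\le3\varepsilon w$. Call a point good if the average of $\dot\gamma\cdot e$ is at least $0.99$ on every interval of $\alpha^+$ having that point as an end. By the one-sided Hardy–Littlewood inequality, the remaining points have measure at most $600\varepsilon w<w/3$.

On each side choose a good point in the middle third of the extension, or the end of $\gamma$ if it was reached. This gives $\gamma=\gamma_-\beta\gamma_+$ with $\alpha\subset\beta$. We claim that $|M(\beta-\bar\beta,\gamma_\pm)|\le Cw$. Let $t'$ be arclength on $\gamma_\pm$, and $t$ arclength on $\beta$ or $\bar\beta$, measured from the cut. There are three regions.

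* Within $\alpha^+$, goodness separates the two points by at least $0.99(t+t')$, and $\iint dt\,dt'/(t+t')\le Cw$.
* Outside $\alpha^+$ but for $t'\le10w$, the induction hypothesis keeps $\gamma_\pm$ a distance $w/4$ from $\beta$. The chord lies within $C\sqrt\varepsilon\,w$ of $\beta$, so the contribution is again $O(w)$.
* For $t'>10w$ the distance is at least $t'/2$. The potential of the closed loop $\beta-\bar\beta$ is then $O(w^2/t'^2)$, which integrates to $O(w)$.

Minimality now gives $K(\beta)\le K(\bar\beta)+Cw$. By (14), the excess of $\beta$ is at most $Cw/\kappa\le\varepsilon w$. This proves (15).

For (16), write $\gamma=\gamma_-\alpha\gamma_+$. By (15), points separated by an arclength $t\ge R$ are at least $t/2$ apart. The potential of a straight segment is everywhere $O(\lambda)$. Both $M(\alpha,\gamma_\pm)$ and $M(\bar\alpha,\gamma_\pm)$ are therefore $O((|\alpha|+R^2)\lambda)$. Replacing $\alpha$ by $\bar\alpha$ gives the same upper bound on $M(\alpha)+gX(\alpha)$. Since $g|X|\le M/2+Cn$, Eq. (16) follows. We take $C_1$ large enough that straight segments obey it too.

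## IV. Beyond the Flory argument

A heuristic remark explains the logarithm in (4). The Flory argument balances the elastic cost $u^2\lambda/L$ against the total disorder energy $\sqrt{L\lambda}$, to which each shell contributes a variance of order $L$. But shells with $s\gg u$ act equally on all competing lines, and shells with $s\ll u$ are exploited almost equally well by all of them. The relevant energy is only $\sqrt L$, which suggests $u\sim L^{3/4}\lambda^{-1/2}$. To prove this, we must cut and rejoin lines with errors no larger than $\sqrt L$.

For $B\ge L^{1/12}$, call a curve *$B$-flat* if each of its arcs satisfies
$$
|\alpha|\le2\ell(\alpha)+B^3,\quad \max_{x\in\alpha}\operatorname{dist}(x,\bar\alpha)\le B|\alpha|^{2/3},\quad M(\alpha)\le C_1(|\alpha|+B^3)\lambda . \tag{17}
$$
Let $D$ be a large constant multiple of $B^3$.

The chords of nested arcs $\alpha\subset\alpha'$ of such a curve make an angle at most $CB|\alpha|^{-1/3}$. This is trivial for $|\alpha|\le D$. If $|\alpha|>D$ and $|\alpha'|\le2|\alpha|$, the second condition bounds the sine of the angle. Opposite orientations would give $\ell(\alpha')\le|\alpha'|-1.4|\alpha|\le0.3|\alpha'|$, contrary to the first condition. The general case follows by doubling the arc repeatedly and summing the angles.

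A *$B$-chain* is a concatenation $\Gamma=\alpha_1\cdots\alpha_k$ of at most five $B$-flat curves, of total length $O(L)$, whose chords make angles at most $B\ell_i^{-1/3}$ with one fixed direction. Here $\ell_i=\ell(\alpha_i)$. We have just seen that cutting a $B$-flat curve produces a $CB$-chain.

*With $\Delta(w)=B^2w^{1/3}+B^3\lambda$, every $B$-chain satisfies*
$$
|M(\alpha_i-\bar\alpha_i,\alpha_j)|\le C\Delta(|\alpha_i|),\qquad j\ne i, \tag{18}
$$
$$
K(\Gamma)=\sum_iK(\alpha_i)+\Bigl[m\Bigl(\sum_i\ell_i\Bigr)-m(\ell(\Gamma))\Bigr]+O(\Delta(|\Gamma|)). \tag{19}
$$
The bracket is nonnegative and represents the bending energy.

To prove (18), put $w=|\alpha_i|$. Measure arclength from the end of $\alpha_i$ that faces $\alpha_j$, calling it $t$ on $\alpha_i$ and $t'$ in the other direction along $\Gamma$. The displacement over an arclength $t'$ is a sum of at most five chords. By the angle bounds, its component along the fixed direction has modulus at least $t'/3-CB^3$, and its transverse component is $O(Bt'^{2/3})$.

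Suppose first that $w\le D$. The region $t'\le CD$ contributes $O(B^3\lambda)$, by (17) and the Cauchy–Schwarz inequality for $M$. In the remaining region the potential of the loop $\alpha_i-\bar\alpha_i$ is $O(D^2/t'^2)$, which contributes $O(D)$.

For $w>D$, use coordinates $(z,\mathbf r)$ with axis $\bar\alpha_i$, and primes for points of $\alpha_j$. Then
$$
|\mathbf r|\le CBt^{2/3},\qquad |\mathbf r'|\le CB(t'^{2/3}+w^{-1/3}t'), \tag{20}
$$
and $|z-z'|\ge c(t+t')$ when $t+t'\ge D$. The projection of $\alpha_i$ on the axis carries the same current as $\bar\alpha_i$, even if there are overhangs. The quantity in (18) therefore equals
$$
\iint\bigl[G(z-z',\mathbf r-\mathbf r')-G(z-z',-\mathbf r')\bigr]dz\,dz'+\iint G\,d\mathbf r\cdot d\mathbf r' . \tag{21}
$$

The square $t,t'\le D$ again contributes $O(B^3\lambda)$ by Cauchy–Schwarz. Its complement consists of at most two rectangles. On each, we integrate the second term by parts in $t$ and in $t'$. The resulting bulk term and the first term of (21) are bounded by
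$$
C\iint\frac{|\mathbf r|(|\mathbf r|+|\mathbf r'|)}{(t+t')^3}\,dt\,dt'\le CB^2\int_0^w\bigl(t^{-2/3}+w^{-1/3}t^{-1/3}\bigr)dt\le CB^2w^{1/3}.
$$
Edge terms are bounded by integrals of $C|\mathbf r||\mathbf r'|/(t+t')^2$, and corner terms by $C|\mathbf r||\mathbf r'|/(t+t')$. They vanish at $t=0$ and $t=w$, where $\mathbf r=0$. By (20), the edge $t=D$ gives $O(B^3\lambda)$, while the edges of fixed $t'$ and the corners give $O(B^2w^{1/3})$. This proves (18).

For (19), apply (18) twice to replace each $M(\alpha_i,\alpha_j)$ by $M(\bar\alpha_i,\bar\alpha_j)$. We then straighten the polygon of chords. Consider two points on different sides, separated by a length $t$ along the polygon. Pairs with $t\le D$ contribute $O(B^3\lambda)$ before and after straightening.

For $t>D$, project onto the longest straight portion between the points. The angle bounds show that their distance is at least $t-CB^2t^{1/3}$. Thus $G$ changes by $O(B^2t^{-5/3})$, to be integrated with weight at most $t\,dt$. Replacing the scalar product of the tangents by one costs at most $CB^2l^{-2/3}\cdot l\ln(2|\Gamma|/l)$, where $l=\min(\ell_i,\ell_j)$. Both errors are $O(B^2|\Gamma|^{1/3})$. After straightening, the cross terms sum to $m(\sum\ell_i)-\sum m(\ell_i)$, which gives (19).

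We also need a first bound on fluctuations. *Outside an event of probability $O(L^{-10})$, for all $a,b$ in $|x|\le40L$,*
$$
|F(a,b)-f(\ell)|\le C(\sqrt\ell+R)\lambda,\qquad\ell=|a-b| . \tag{22}
$$
By (16) we may minimize over curves with $|\gamma|\le2\ell+R$ and $M\le C(\ell+R^2)\lambda$. This minimum is a Lipschitz function of $W$, with squared Lipschitz constant $S=C(\ell+R^2)\lambda$. It deviates from its mean by more than $x$ with probability at most $2e^{-x^2/2S}$ [15]. This gives (22) simultaneously on a grid of end points of spacing $1/L$. Attaching a segment of length $O(1/L)$ changes the energy by $O(R)$, so both $F$ and $f$ can be interpolated with this error.

Let $\Omega$ be the event that (12) and (22) hold. Consider all ground states whose ends satisfy $|a|+10|a-b|\le30L$. *On $\Omega$, these are all $B$-flat with*
$$
B=CL^{1/12}. \tag{23}
$$

For an arc $\alpha$ of such a ground state, let $u_\alpha$ be the distance of its arclength midpoint from its chord. Define $B$ as the larger of $L^{1/12}$ and the supremum of $u_\alpha/|\alpha|^{2/3}$ over the whole family. Repeated bisection, together with (15) and (16), shows that all these ground states are $3B$-flat.

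If $B>L^{1/12}$, choose $\gamma=\gamma_-\alpha\gamma_+$ with $u_\alpha\ge\frac12Bw^{2/3}$, where $w=|\alpha|$. Then $w\ge B^3\ge L^{1/4}$. Equation (15) gives $u_\alpha\le C\sqrt\varepsilon\,w$, hence $B\le C\sqrt\varepsilon\,w^{1/3}$. Let $\ell=\ell(\alpha)$, and let $\ell_1,\ell_2$ be the chord lengths of the two halves. Since $(\ell_1+\ell_2)^2\ge\ell^2+4u_\alpha^2$, the detour $\delta=\ell_1+\ell_2-\ell$ is at least $\frac12B^2w^{1/3}$.

Cut the second half once more, at distance $\ell-\ell_1$ from the midpoint. The third piece has a chord of length at least $\delta$, and its reduced energy is at least $-CR$ by (14). Equations (7), (19) and (22) give
$$
K(\alpha)\ge f(\ell_1)+f(\ell-\ell_1)+c\lambda\delta-C\lambda\sqrt w-C\Delta(w).
$$

For comparison, divide $\bar\alpha$ into segments of lengths $\ell_1$ and $\ell-\ell_1$, and span each by a ground state. These belong to the same family, because their chords are at most $\frac23\ell(\gamma)$ and they start within $2\ell(\gamma)$ of the start of $\gamma$. Their concatenation $\alpha'$ has no bending energy, so
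$$
K(\alpha')\le f(\ell_1)+f(\ell-\ell_1)+C\lambda\sqrt w+C\Delta(w).
$$
Both $\gamma_-\alpha\gamma_+$ and $\gamma_-\alpha'\gamma_+$ are $CB$-chains. By (18), $M(\alpha-\alpha',\gamma_\pm)=O(\Delta(w))$. Minimality of $\gamma$ therefore requires
$$
c\lambda B^2w^{1/3}\le C\lambda\sqrt w+CB^2w^{1/3}+C\lambda B^3 . \tag{24}
$$
For large $L$ the second term on the right is absorbed on the left. So is the third, once $\varepsilon$ is fixed small enough; this choice determines $\kappa_0$. We are left with $B^2\le Cw^{1/6}\le CL^{1/6}$, which proves (23).

From now on the error in (19) is $O(\sqrt L)$.

## V. Energy fluctuations

We first show that the energy is insensitive to small displacements of the ends. Put $h=L^{3/4}\lambda^{-2}$. *Let $|a|,|b|\le3L$ and $L/(3\lambda)\le|a-b|\le2L$. Suppose that $y=O(h)$ and that its component along $b-a$ is $O(\sqrt L)$. Then on $\Omega$*
$$
|F(a,b+y)-F(a,b)|\le C\sqrt L . \tag{25}
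$$

For $\ell\le\ell'\le2L/\lambda^2$, the error in (22) is $O(\sqrt L)$. We may append a straight segment to a ground state of chord $\ell$, or cut one of chord $\ell'$ at distance $\ell$ from its start. With (14) and (19), these two operations give
$$
|f(\ell')-f(\ell)|\le C(\ell'-\ell+\sqrt L). \tag{26}
$$

Now choose $p$ on a ground state from $a$ to $b$, at distance $w=L/\lambda^2$ from $b$. Replace the last piece by a ground state from $p$ to $b+y$. All chord directions involved differ by $O(Bw^{-1/3})=O(\lambda L^{-1/4})$, so both curves are $CB$-chains. The length of the last chord changes by $O(\sqrt L)$. By (22) and (26), its reduced energy increases by at most $C\sqrt L$.

The detour $|p-a|+|b-p|-|b-a|$ changes by $O(h\lambda L^{-1/4})=O(\sqrt L/\lambda)$, because its gradient in $b$ is a difference of two chord directions. The bracket in (19) hence changes by $O(\sqrt L)$. Exchanging $b$ and $b+y$ completes the proof of (25). Averaging (25) for longitudinal $y$ shows that (26) also holds for $L/(2\lambda)\le\ell\le\ell'\le2L$.

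Let $\mathcal T$ be the cylinder $0\le z\le L$, $|\mathbf r|\le u_0=CL^{3/4}$. By (23) we can choose $C$ so that, on $\Omega$, ground states from $0$ to $Le_z$ stay within $u_0$ of the axis. For $a,b\in\mathcal T$ with $z_b-z_a\ge L/(2\lambda)$, let $\gamma^0$ be the axis segment between their heights. Define $\xi$ by
$$
F(a,b)=f(\ell)+gZ(z_a,z_b)+\xi(a,b),\qquad Z=\sum_{s>h}X_s(\gamma^0), \tag{27}
$$
where $\ell=|a-b|$. The term $Z$ is Gaussian and additive along the axis. *The remainder satisfies*
$$
\operatorname{Prob}\bigl(|\xi(a,b)|>C\sqrt L+x\sqrt{\ell\mu}\bigr)\le Ce^{-cx}+CL^{-10}. \tag{28}
$$

To see this, let $y$ be uniform on the transverse disc of radius $h$, and denote its average by a bar. Define
$$
\Phi_y=\min_\gamma K(\gamma+y)-gZ,\qquad\Phi=\overline{\Phi_y},
$$
where $\gamma$ runs over the $B$-flat curves from $a$ to $b$. On $\Omega$, Eqs. (23) and (25) give $\Phi=F(a,b)-gZ+O(\sqrt L)$. It thus suffices to prove concentration of $\Phi$. We may restrict $\gamma$ to a finite set and afterwards exhaust a dense set, since the following bounds are uniform.

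Let $\gamma_y$ be the minimizing curve, including its translation by $y$, with ties broken in a fixed order. The gradient of $\Phi_y$ with respect to $W$ is $gY_{\gamma_y}$ in shells $s\le h$, and $g(Y_{\gamma_y}-Y_{\gamma^0})$ in shells $s>h$. We write $\nabla_Q$ for the part of the gradient in the cell $Q$.

For $s\le h$, $\nabla_Q\Phi_y$ vanishes unless $\gamma_y$ meets $Q'$. The law of $\gamma_y-y$ does not depend on $y$. By (17), the part of this curve within $Ch$ of $Q'$ lies in one arc of length $O(h)$. The shifts that make it meet $Q'$ therefore have area $O(hs)$. Jointly in $W$ and $y$, the event $\nabla_Q\Phi_y\ne0$ has probability at most $p_s=\min(1,Cs/h)$. For $s>h$ we put $p_s=1$.

We use two standard properties of the Ornstein–Uhlenbeck semigroup $P_t$ [16]:
$$
\operatorname{Var}\Psi=2\int_0^\infty e^{-2t}\sum_Q\|P_t\nabla_Q\Psi\|_2^2\,dt,\qquad \|P_tv\|_2\le\|v\|_{1+e^{-2t}} .
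$$
Take $\Psi=e^{\theta\Phi/2}$. Jensen's inequality in $y$, followed by Hölder's inequality in $(W,y)$, gives
$$
\|\nabla_Q\Psi\|_{1+e^{-2t}}^2\le\frac{\theta^2}4\,p_s^{\tanh t}\,\bigl\langle\Psi^2\,\overline{|\nabla_Q\Phi_y|^2}\bigr\rangle .
$$
After the $t$-integration we obtain $\operatorname{Var}\Psi\le C\theta^2S\langle\Psi^2\rangle$, with
$$
S=\sup_{\gamma,y}\Biggl[\sum_{s\le h}\frac{M_s(\gamma)}{1+\ln(h/s)}+\sum_{s>h}M_s\bigl((\gamma+y)-\gamma^0\bigr)\Biggr]. \tag{29}
$$
The last argument is a difference of currents. There are three ranges of shells.

* Shells $s\le\sqrt L$ have weight $O(1/\lambda)$. Since $M\le C\ell\lambda$, together they give $O(\ell)$.
* For $s>\sqrt L$, a flat curve has length $O(s)$ in any ball of radius $4s$, so $M_s\le C\ell$ by (9). The shells up to $h$ give a harmonic sum of size $O(\ell\mu)$. The $O(\mu)$ shells between $h$ and $u_0$ also give $O(\ell\mu)$.
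* For $s>u_0$, compare the curve with its projection on the axis in (8), integrating the transverse part by parts. The difference of the two $Y$'s is $O(u_0s^{-5/2})$ on a set of measure $O(s^3(\ell+s))$. Each shell gives $O(\ell u_0^2/s^2+u_0^2/s)$, and the sum is $O(\ell)$.

Thus $S\le C\ell\mu$. For $|\theta|\le c/\sqrt{\ell\mu}$ we have
$$
\langle e^{\theta\Phi}\rangle\le(1-C\theta^2\ell\mu)^{-1}\langle e^{\theta\Phi/2}\rangle^2 .
$$
Iterating with $\theta/2,\theta/4,\dots$, as in Ref. [15], gives $\langle e^{\theta(\Phi-\langle\Phi\rangle)}\rangle\le C$. This proves (28).

The kernel $\sum_{s>h}G_s$ is $O(1/h)$ everywhere and equals $1/|x|$ for $|x|>4h$. Therefore
$$
\langle Z(0,L)^2\rangle=2L\ln(L/h)+O(L)=\tfrac12L\lambda+O(L\mu). \tag{30}
$$
By (28), $\langle\xi(0,Le_z)^2\rangle=O(L\mu)$. The Gaussian term thus dominates (27), which proves the limit law and Eq. (5).

We will also need (28) for end points that depend on the disorder. Fix $O(\lambda)$ pairs of transverse planes, each pair separated by at least $L/(2\lambda)$. Each section of $\mathcal T$ has a grid of spacing $h$ with $O(\lambda^4)$ points. Apply (28) to all grid pairs with $x=C\mu$, and interpolate using (25) and (26). With probability tending to one,
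$$
|\xi(a,b)|\le C\bigl(\sqrt L+\sqrt\ell\,\mu^{3/2}\bigr) \tag{31}
$$
for all $a,b\in\mathcal T$ in these pairs of planes.

## VI. Roughness and line tension

Suppose that a ground state from $0$ to $Le_z$ crosses the plane at height $z$ at distance $r$ from the axis, where $z$ and $L-z$ are at least $L/(2\lambda)$. The two chords through the crossing have total length $L+\delta$, with $\delta\ge r^2/L$. Equations (7), (19), (26) and (31) give
$$
F(0,Le_z)\ge f(z)+f(L-z)+gZ(0,L)+(2\lambda-C)\delta-C\sqrt L\,\mu^{3/2}. \tag{32}
$$
Joining two ground states at $ze_z$ gives instead
$$
F(0,Le_z)\le f(z)+f(L-z)+gZ(0,L)+C\sqrt L\,\mu^{3/2}. \tag{33}
$$
The large random term $Z$ cancels in the comparison, and we find $r\le CL^{3/4}\lambda^{-1/2}\mu^{3/4}$.

This holds simultaneously at the heights $jL/\lceil\lambda\rceil$. Between the first crossings of successive planes, (17) and (23) allow a further displacement of only $O(L^{3/4}\lambda^{-2/3})$. The upper bound in (4) follows.

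Equations (31)–(33) also imply
$$
f(L)=f(z)+f(L-z)+O(\sqrt L\,\mu^{3/2}).
$$
Taking $z=L/2$ and summing over doublings shows that $f_\infty(L)=\lim_n2^{-n}f(2^nL)$ exists and differs from $f(L)$ by $O(\sqrt L\,\mu^{3/2})$. The ratio $f_\infty(L)/L$ is invariant under $L\to2L$. The choice $z=L/3$ shows that it is also invariant under $L\to3L$. It is continuous by (26), hence constant. Adding $m(L)$ proves (6).

For the lower bound in (4) we compare parallel lines. Put
$$
u_1=L^{3/4}\lambda^{-1/2}\mu^{-2},\qquad d=u_1\mu^{1/2},\qquad w=L\mu^{-3}.
$$
Fix an integer $n$, and let $y_i=i\,d\,e_x$ and $F_i=F(y_i,y_i+Le_z)$ for $i=1,\dots,n$. Let $A_i$ be the event that some ground state with these ends stays within $u_1$ of its chord. We call this neighborhood of the chord tube $i$. All the $A_i$ have the same probability. We will show that any two occur together with probability tending to zero.

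On $A_i$, cut the confined ground state at heights $w$ and $L-w$. Replace its end pieces by ground states leading to $y_j$ and $y_j+Le_z$. Both curves are $CB$-chains. Each chord exceeds its vertical extent by $O(d^2/w)=O(\sqrt L/\lambda)$, so the bending energies are $O(\sqrt L)$. For the end pieces, the right side of (31) is also $O(\sqrt L)$, and $Z$ is unchanged. With (26) this gives $F_j\le F_i+C_n\sqrt L$.

Let $T_i$ be the minimum of $K$ restricted to tube $i$. Apart from an event of vanishing probability, we have shown that
$$
A_i\cap A_j\quad\text{implies}\quad|T_i-T_j|\le C_n\sqrt L . \tag{34}
$$

Such a small difference is unlikely. Write $V=\rho*V_0$, where $V_0$ is a free field with Cameron–Martin norm $\|\psi\|^2=(4\pi)^{-1}\int|\nabla\psi|^2$. Choose $\psi=\chi(r)\eta(z)e_z$, with $r$ measured from the axis of tube $i$. The function $\chi$ equals one for $r\le2u_1$, vanishes for $r\ge d/2$, and is linear in $\ln r$ in between. The function $\eta$ equals one on $[-L,2L]$ and falls linearly to zero over a further distance $L$. Then
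$$
\|\psi\|^2\le CL/\ln(d/u_1)+Cd^2/L=o(L).
$$

Decompose $V_0=\mathcal N\psi/\|\psi\|+V_0'$, where $\mathcal N$ is a standard Gaussian variable independent of $V_0'$. The line integral of $\rho*\psi$ is exactly $L$ for every admissible curve in tube $i$, and zero in tube $j$. Conditionally on $V_0'$, the difference $T_i-T_j$ is therefore Gaussian with standard deviation $gL/\|\psi\|\gg\sqrt L$.

By (34), $\operatorname{Prob}(A_i\cap A_j)\to0$ for $i\ne j$. Hence $n\operatorname{Prob}(A_1)\le1+o(1)$. Since $n$ is arbitrary, $\operatorname{Prob}(A_1)\to0$. This completes the proof of (4).

## VII. Summary and Conclusion

For a vortex line with its full nonlocal self-interaction and a large core energy, we have proved $\zeta=3/4$ and $\omega=1/2$ together with their logarithmic corrections. Up to powers of $\ln\ln L$, the line is straighter than the Flory estimate by a factor $(\ln L)^{1/4}$. In the original units, its ground state energy is asymptotically Gaussian with
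$$
\text{mean}\simeq\pi JL\ln L,\qquad \text{variance}\simeq\frac\pi2\,\sigma J^2L\ln L .
$$

A straight line has variance $g^2m(L)$, which corresponds to $2\pi\sigma J^2L\ln L$. The ratio $1/4=1-\zeta$ is independent of the disorder strength and of the core. It arises because only disorder on scales between $u$ and $L$ contributes to the leading fluctuations once the line has relaxed.

Since $\zeta<1$ and the coefficient of $L\ln L$ in the mean energy is that of the pure system, the single line stability criterion of Ref. [1] is satisfied. Our proof does not cover positive temperature, small core energy or a finite density of interacting loops. In particular, it does not by itself establish long range order in (1).
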